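# The stability of Katok's entropy inequality on surfaces

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $S$ be a closed surface of negative Euler characteristic and $g$ a smooth Riemannian metric on $S$ of area $2\pi|\chi(S)|$. By a theorem of Katok, the topological entropy of the geodesic flow of $g$ is at least $1$, with equality only for hyperbolic metrics.

We prove that this theorem is stable, with no assumption on the curvature. If the entropy is at most $1+\delta$, then the distance function of $g$ differs everywhere by $O(\sqrt\delta\,|\log\delta|)$ from that of the hyperbolic metric in its conformal class. The exponent $\frac12$ is optimal, and the statement is false for the volume entropy. We also show that closed surfaces of bounded area, diameter and topological entropy are precompact in the Gromov–Hausdorff topology, and we bound the number of points at which a sequence of conformal metrics of bounded area and entropy can blow up.

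## Introduction

Let $S$ be a closed connected surface with a smooth Riemannian metric $g$, and denote by $h_{top}(g)$ the topological entropy of its geodesic flow. In 1982 Katok [10] proved that if $\chi(S)<0$, then
$$h_{top}(g)^2\,\operatorname{area}(g)\ \ge\ 2\pi|\chi(S)|, \tag{1}$$
and that equality holds only in constant curvature. Besson, Courtois and Gallot [4] extended this to closed hyperbolic manifolds of every dimension. We are concerned with the case of almost equality.

**Stability problem.** *If a metric almost minimizes the entropy among the metrics of the same volume, is it close to a metric of constant curvature?*

For the volume entropy this question was raised by Courtois; see the introduction of [13]. In dimension at least three it was studied under a lower bound on the Ricci curvature by Bessières, Besson, Courtois and Gallot [3]. For negatively curved surfaces, an effective version of Katok's theorem is due to Butt [6].

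Without curvature bounds, Song [13] proved that in dimension at least three an almost minimizing metric is Gromov–Hausdorff close to the hyperbolic one *after a set of small volume has been removed*. As he points out, something must be removed, since long thin threads hardly change the volume or the volume entropy.

We solve the problem for the topological entropy on surfaces. In this case nothing has to be removed.

#### Two entropies

The volume entropy $h_{vol}(g)$ is the exponential growth rate of the area of balls in the universal cover. Manning [12] showed that
$$h_{vol}(g)\le h_{top}(g),$$
with equality if the curvature is nonpositive. Inequality (1) already holds for $h_{vol}$. Our results depend on the difference between the two entropies, that is, on geodesics which are not minimizing in the universal cover.

#### Fingers

We write $d_g$ and $\ell_g$ for distance and length with respect to $g$.

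**Definition.** Let $k\ge2$ be an integer. A *$k$-finger* of $(S,g)$ is a closed disc $D\subset S$ with smooth boundary which contains a point $p$ such that
$$d_g(p,\partial D)>\tfrac k4\,\ell_g(\partial D).$$

No condition is imposed on the curvature of $D$ or of its boundary, and $D$ may be arbitrarily small.

#### Formulation of the results

If $\chi(S)<0$, every metric on $S$ is conformal to exactly one metric $g_0$ of curvature $-1$. We abbreviate $d_0=d_{g_0}$ and $\ell_0=\ell_{g_0}$, and we mark distances in the universal cover by a tilde.

**Theorem A.** *Let $(S,g_0)$ be a closed hyperbolic surface of injectivity radius at least $i_0>0$. There are constants $\delta_0,C>0$, depending only on $\chi(S)$ and $i_0$, with the following property. Let $0<\delta\le\delta_0$, and let $g$ be a smooth metric conformal to $g_0$ such that*
$$\operatorname{area}(g)=\operatorname{area}(g_0),\qquad h_{top}(g)\le 1+\delta. \tag{H}$$
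*Then*

(i) $|d_g-d_0|\le C\sqrt\delta\,|\log\delta|$ *on $S\times S$;*

(ii) $|\tilde d_g-\tilde d_0|\le C\sqrt\delta\,|\log\delta|\,(1+\tilde d_0)$ *on $\tilde S\times\tilde S$.*

In particular, the Gromov–Hausdorff distance between $(S,g)$ and $(S,g_0)$ is $O(\sqrt\delta\,|\log\delta|)$. Far from the minimum, and on surfaces of any topological type, the entropy still controls the geometry.

**Theorem B.** *Let $(S,g)$ be a closed connected Riemannian surface of area $A$ and topological entropy $h$. A subset of $S$ whose points have mutual distance at least $\varepsilon$ has at most*
$$1+1250\,\frac{A}{\varepsilon^2}+200\Big(2+\frac{h^2A}{2\pi}\Big)\frac{\operatorname{diam}(g)}{\varepsilon}$$
*elements. Consequently, any family of closed connected surfaces with bounded area, diameter and topological entropy is precompact in the Gromov–Hausdorff topology.*

The proofs go as follows. We place a cone point of order $k$ deep inside each $k$-finger and pass to the universal cover of the resulting orbifold. Shortest paths in this cover go around the fingers, so they project to true geodesics of $g$. Katok's argument then shows that each $k$-finger adds $2\pi(1-\frac1k)$ to the right-hand side of (1), however small its area is. Theorem B follows by slicing the surface.

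Under (H) there are no fingers at all, which controls $d_g$ at small scales. Moreover, hyperbolic geodesics are on average almost minimizing for $g$. To pass from this average to a *given* pair of points, we bend the nearby hyperbolic geodesics towards or away from the segment joining the two points. The bending changes the density of the geodesics mainly in a thin tube around the segment, and this yields an estimate for the conformal factor along the tube.

*Remark.* Branched coverings were used by Bolotin and Kozlov [5] to find chaotic motions near the singularities of a potential. They also note the entropy estimate which then follows from Katok's formula. Proposition 2.1 below adapts their idea to smooth metrics, with the finger condition in place of a singularity. Other geometric configurations that force entropy were found by Denvir and MacKay [7] and by Alves, Dahinden, Meiwes and Merlin [1]. The principle that equidistribution of hyperbolic geodesics excludes shortcuts appears, in qualitative form, in [13].

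#### The case of a fixed conformal class

Barthelmé and Erchenko [2] proved a precompactness theorem for nonpositively curved metrics of fixed area and conformal class. Under an entropy bound instead of a curvature bound, compactness can fail only at a controlled number of points.

**Theorem C.** *Let $g_n$ be a sequence of smooth metrics in a fixed conformal class on a closed connected surface $S$, with $\operatorname{area}(g_n)=1$ and $h_{top}(g_n)\le h$. Then there is a set $P\subset S$ with*
$$\#P\le\chi(S)+\frac{h^2}{2\pi}$$
*such that a subsequence of the functions $d_{g_n}$ converges locally uniformly on $(S\setminus P)\times(S\setminus P)$ to a continuous pseudometric. If $h^2<2\pi(1-\chi(S))$, the convergence is uniform on $S\times S$.*

#### Two questions

I. The exponent $\frac12$ in Theorem A cannot be raised, but we do not know the best power of the logarithm. What is the exact modulus of stability?

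II. Is an almost minimizer of the topological entropy on a hyperbolic manifold of dimension at least three Gromov–Hausdorff close to the hyperbolic metric? Our method does not decide this, since it uses coverings branched over points.

Section 1 collects the definitions and the consequences of Katok's argument that we need. Section 2 treats fingers, and Section 3 contains the bending construction. The three theorems are proved in Section 4 and tested on examples in Section 5. Appendix A recalls Katok's argument.

## 1. Definitions and Tools

In this section we recall the two entropies and derive two integral estimates from (H).

### 1.1 Entropy

Endow the unit tangent bundle of $(S,g)$ with a distance for which the projection to $S$ is $1$-Lipschitz. A set of unit vectors is *$(T,\varepsilon)$-separated* if the orbits of any two of its elements are at distance at least $\varepsilon$ at some time in $[0,T]$. If $N(T,\varepsilon)$ is the largest cardinality of such a set, then
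$$h_{top}(g)=\sup_{\varepsilon>0}\ \limsup_{T\to\infty}\frac1T\log N(T,\varepsilon).$$
This number does not change under finite coverings.

Let $\Gamma$ be a discrete cocompact group of isometries of the hyperbolic plane $\mathbb H^2$, possibly with torsion. Let $\rho\ge0$ be a continuous $\Gamma$-invariant function with discrete zero set. Multiplying the hyperbolic length element by $\rho$ gives a length metric $\tilde d_\rho$. It induces the usual topology and is complete by cocompactness, so any two points are joined by a shortest path. We set
$$h(\Gamma,\rho)=\limsup_{T\to\infty}\frac1T\log\#\{\gamma\in\Gamma\mid \tilde d_\rho(o,\gamma o)\le T\}.$$
This number is positive and does not depend on $o$. If $S=\mathbb H^2/\Gamma$ is a closed hyperbolic surface and $g=\rho^2g_0$ is a smooth metric, then $h(\Gamma,\rho)=h_{vol}(g)$.

Denote by $c_v$ the hyperbolic geodesic with unit initial vector $v$, and by $m$ the Liouville probability measure on $T^1\mathbb H^2/\Gamma$. We write $\langle f\rangle$ for the mean of a function $f$ over $\mathbb H^2/\Gamma$ with respect to hyperbolic area.

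**Proposition 1.1 (Katok).** *For every $L>0$,*
$$\frac1{h(\Gamma,\rho)}\ \le\ \frac1L\int\tilde d_\rho\big(c_v(0),c_v(L)\big)\,dm(v)\ \le\ \langle\rho\rangle\ \le\ \langle\rho^2\rangle^{1/2}.$$

The proof is recalled in Appendix A.

### 1.2 The defect of a segment

Whenever (H) is assumed, we write $g=\rho^2g_0$ and $u=\rho-1$, and we use the same letters for the lifts to $\mathbb H^2$. The letter $C$ then denotes constants which depend only on $\chi(S)$ and $i_0$, and $\delta_0$ is taken small in terms of these two numbers.

The *defect* of a hyperbolic segment $c\subset\mathbb H^2$ with endpoints $x,y$ is
$$\Delta(c)=\ell_g(c)-\tilde d_g(x,y)\ \ge 0 .$$
By the triangle inequality, the defect of a subsegment of $c$ is at most $\Delta(c)$.

**Lemma 1.2.** *Assume* (H). *Then*
$$\langle u^2\rangle\le2\delta\qquad\text{and}\qquad\int\Delta\big(c_v|_{[0,4]}\big)\,dm(v)\le4\delta .$$

*Proof.* We have $\langle\rho^2\rangle=1$, and $h_{vol}(g)\le1+\delta$ by Manning's inequality. Hence all four terms in Proposition 1.1 lie in $[1-\delta,1]$. The first claim follows from $\langle u^2\rangle=2-2\langle\rho\rangle$. The second follows from $\int\ell_g(c_v|_{[0,4]})\,dm=4\langle\rho\rangle$. ∎

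## 2. Fingers to Cone Points

Here we show that every finger costs a definite amount of entropy. We then deduce that almost minimizing metrics are controlled at small scales.

### 2.1 The finger inequality

**Proposition 2.1.** *Let $(S,g)$ be a closed connected Riemannian surface. Let $D_1,\dots,D_N\subset S$, $N\ge0$, be pairwise disjoint, where $D_i$ is a $k_i$-finger. Then*
$$h_{top}(g)^2\,\operatorname{area}(g)\ \ge\ 2\pi\Big(\sum_{i=1}^N\big(1-\tfrac1{k_i}\big)-\chi(S)\Big). \tag{2}$$

*Proof.* Passing to the orientation cover doubles both sides, so we may assume that $S$ is oriented. We may also assume that the right-hand side is positive. Put $\ell_i=\ell_g(\partial D_i)$, and choose $p_i\in D_i$ and $\varepsilon_0>0$ such that
$$d_g(p_i,\partial D_i)\ge \tfrac14k_i\ell_i+\varepsilon_0\quad\text{for all } i.$$

We apply the uniformization theorem with ramification [8, IV.9] to the conformal structure of $g$. It provides a cocompact Fuchsian group $\Gamma$ and a holomorphic map $\pi:\mathbb H^2\to\mathbb H^2/\Gamma=S$ which has local degree $k_i$ over $p_i$ and is unbranched elsewhere. By Gauss–Bonnet, the hyperbolic area of $\mathbb H^2/\Gamma$ is the right-hand side of (2).

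The pull-back $\pi^*g$ is $\rho^2$ times the hyperbolic metric, where $\rho$ is continuous and vanishes exactly over the points $p_i$. Proposition 1.1 therefore gives (2) with $h(\Gamma,\rho)$ in place of $h_{top}(g)$. It remains to prove that $h_{top}(g)\ge h(\Gamma,\rho)$.

Choose $o\in\mathbb H^2$ such that $\pi(o)$ lies in none of the discs. For each $\gamma\in\Gamma\setminus\{1\}$, choose a $\tilde d_\rho$-shortest path from $o$ to $\gamma o$, and let $c_\gamma$ be its projection to $S$, parametrized by arc length.

Each component $\tilde D$ of $\pi^{-1}(D_i)$ is a disc whose boundary has length $k_i\ell_i$. A subarc of a shortest path with both endpoints on $\partial\tilde D$ thus has length at most $k_i\ell_i/2$, and each of its points is within $k_i\ell_i/4$ of $\partial\tilde D$. Since $\pi$ does not increase distances, $c_\gamma$ stays at distance at least $\varepsilon_0$ from all the points $p_i$. In particular, $c_\gamma$ is a geodesic loop of $g$.

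Let $\varepsilon>0$ be smaller than a third of $\varepsilon_0$ and of the injectivity radius of $g$. Suppose that $c_\gamma$ and $c_{\gamma'}$ have lengths $L\le L'\le L+\varepsilon$, and that $d_g(c_\gamma(t),c_{\gamma'}(t))<\varepsilon$ for all $t\in[0,L]$. The short geodesics from $c_\gamma(t)$ to $c_{\gamma'}(t)$ avoid the points $p_i$. The remaining piece of $c_{\gamma'}$ lies in the $2\varepsilon$-ball around $\pi(o)$, which is a disc containing no $p_i$. Hence the two loops are homotopic with fixed base point in $S\setminus\{p_1,\dots,p_N\}$, and so $\gamma=\gamma'$.

Dividing $[0,T]$ into intervals of length $\varepsilon$, we obtain
$$\#\{\gamma\ne1\mid\tilde d_\rho(o,\gamma o)\le T\}\le(T/\varepsilon+1)\,N(T,\varepsilon).$$
Thus $h(\Gamma,\rho)\le h_{top}(g)$. ∎

### 2.2 Small balls

**Lemma 2.2.** *Assume* (H). *If $0<a<i_0/2$ and $\tilde d_0(x,y)\le a$, then $\tilde d_g(x,y)\le C(a+\sqrt\delta)$.*

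*Proof.* For small $\delta_0$ we have $(1+\delta)^2|\chi(S)|<|\chi(S)|+\frac12$. By Proposition 2.1 there is then no $2$-finger. So in any smooth disc $D\subset S$, every point is within $\ell_g(\partial D)/2$ of the boundary. Any two points of $D$ are therefore joined inside $D$ by a path of $g$-length at most $\frac32\ell_g(\partial D)$.

Let $B(t)$ be the hyperbolic ball of radius $t$ around $x$. It embeds into $S$ for $t\le2a$. By Lemma 1.2 and the Cauchy–Schwarz inequality,
$$\int_a^{2a}\ell_g(\partial B(t))\,dt\le\int_{B(2a)}(1+|u|)\le C(a^2+a\sqrt\delta).$$
Hence $\ell_g(\partial B(t))\le C(a+\sqrt\delta)$ for some $t\in[a,2a]$, and we take $D=B(t)$. ∎

## 3. Bending Geodesics

Throughout this section we assume (H), and we set
$$\Lambda=|\log\delta|,\qquad\eta=\frac{\sqrt\delta}{\Lambda},\qquad\omega=\sqrt\delta\,\Lambda=\frac\delta\eta .$$
The goal is Proposition 3.2, which estimates the integral of $u$ over a thin tube around an arbitrary hyperbolic segment.

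### 3.1 The Klein model

We identify $\mathbb H^2$, by an arbitrary isometry, with the Klein model in the unit disc of the $(t,p)$-plane. Geodesics are then straight lines. The rectangle
$$R=[-\tfrac14,\tfrac14]\times[-\tfrac34,\tfrac34]$$
lies in the hyperbolic ball of radius $\frac32$ around the origin. We identify a function $c(t)$ with its graph. Then
$$\ell_0(c)=\int F(t,c,c')\,dt,\qquad \ell_g(c)=\ell_0(c)+\int u(t,c)\,F(t,c,c')\,dt, \tag{3}$$
where $F$ is a fixed smooth positive function.

Affine functions $\lambda(t)=a+bt$ solve the Euler–Lagrange equation of $F$. Let $\xi$ be a Lipschitz function on an interval $I$, and suppose that the graphs of $\lambda$ and $\lambda+\xi$ lie in $R$ and have slopes bounded by a universal constant. Taylor's formula and an integration by parts give
$$\ell_0(\lambda+\xi)\le\ell_0(\lambda)+C\max_{\partial I}|\xi|+C\int_I(\xi^2+\xi'^2)\,dt. \tag{4}$$
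If $\xi$ vanishes on $\partial I$, then $\int_I\xi^2\le\int_I\xi'^2$.

Let $\mathcal L$ be the set of affine functions with $|b|\le1$ whose graph over $[-\frac14,\frac14]$ lies in $R$. We write $\Delta(\lambda)$ for the defect of this graph, and $d\lambda=da\,db$.

**Lemma 3.1.** *We have $\int_R u^2\,dt\,dp\le C\delta$ and $\int_{\mathcal L}\Delta(\lambda)\,d\lambda\le C\delta$.*

*Proof.* A hyperbolic ball of radius $3$ covers each point of $S$ at most $C$ times. The first estimate thus follows from Lemma 1.2.

The Liouville measure is the product of arc length and a measure on the space of oriented geodesics, which has a smooth positive density in the coordinates $(a,b)$. The graph of $\lambda\in\mathcal L$ has hyperbolic length at most $3$. It is therefore contained in $c_v|_{[0,4]}$ for all unit vectors $v$ along $\lambda$ which precede its left endpoint by at most $1$. These vectors lie over the ball of radius $3$, and the second estimate also follows from Lemma 1.2. ∎

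### 3.2 A radial map

Let $B_r\subset\mathbb R^2$ be the Euclidean disc of radius $r$ around the origin. For $0<r\le\frac12$ and $|\theta|\le\frac12$, put $A_0=r^2(1+\theta-\theta r^2)$. Define $\Psi(z)=\kappa(z)z$, where $\kappa>0$ is given by
$$\kappa(z)^2=\begin{cases}\dfrac1{1+\theta-\theta r^2}&\text{if }|z|^2\le A_0,\\[3mm]\dfrac{1-\theta r^2/|z|^2}{1-\theta r^2}&\text{if }A_0\le|z|^2\le1,\\[3mm]1&\text{if }|z|\ge1.\end{cases}$$
Then $|\Psi(z)|^2$ is a continuous, increasing, piecewise affine function of $|z|^2$, which takes the value $r^2$ at $A_0$. Hence $\Psi$ preserves $B_1$ and pushes Lebesgue measure forward to the measure with density
$$1+\theta\big(\mathbf 1_{B_r}-r^2\mathbf 1_{B_1}\big)\ \le\ \tfrac32 . \tag{5}$$

Note that $\frac12r^2\le A_0\le\frac32r^2$ and $\frac23\le\kappa^2\le2$. In the middle region we have $\kappa^2-1=\theta r^2(1-|z|^{-2})/(1-\theta r^2)$. It follows that in each of the three regions
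$$|\kappa-1|+|z|\,|\nabla_z\kappa|+|\partial_\theta\kappa|+r|\partial_r\kappa|\le CW,\qquad W(z):=\min\Big(1,\frac{r^2}{|z|^2}\Big)\mathbf 1_{B_1}(z). \tag{6}$$
The function $V(z)=|z|\,W(z)$ satisfies
$$\int V^2\,dz=2\pi r^4\big(\tfrac14+\log\tfrac1r\big). \tag{7}$$

### 3.3 The tube estimate

We consider two choices of an interval $I$, a scale $s(t)$ and a cut-off function $\beta(t)$:

(a) $I=[-T,T]$ with $0<T\le\frac1{16}$, $\quad s=4\eta+T-|t|$, $\quad\beta=\min\big(1,(T-|t|)/\eta\big)$;

(b) $I=[-\frac14,\frac14]$, $\quad s=\frac14$, $\quad\beta=\min(1,2-8|t|)$.

In both cases $\beta$ vanishes on $\partial I$, and
$$4\eta\le s\le\tfrac14,\qquad|s'|\le1,\qquad|\beta'|\le\frac5s,\qquad\int_I\frac{dt}s\le C\Lambda. \tag{8}$$
For $t\in I$, $\lambda(t)=a+bt$ and $z=(z_1,z_2)$ we set
$$r(t)=\sqrt{\eta/s(t)},\qquad z_t(\lambda)=\Big(\frac{\lambda(t)}{s(t)},\,b\Big),\qquad G(t,z)=u(t,sz_1)\,F(t,sz_1,z_2).$$
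For fixed $t$, the change of variables $z=z_t(\lambda)$ gives $d\lambda=s\,dz$. If $|z_t(\lambda)|\le1$ for some $t\in I$, then $\lambda\in\mathcal L$.

**Proposition 3.2.** *In both cases* (a) *and* (b),
$$\Big|\int_I\beta(t)\,s(t)\int_{B_{r(t)}}G(t,z)\,dz\,dt\Big|\le C\delta .$$

*Proof.* Fix a sign and put $\theta(t)=\pm\frac12\beta(t)$. Let $\Psi_t,\kappa_t,W_t,V_t$ be the objects of Section 3.2 for the parameters $r(t)$ and $\theta(t)$. For $\lambda\in\mathcal L$ define the bent curve
$$\hat\lambda(t)=\kappa_t(z_t(\lambda))\,\lambda(t),\qquad t\in I .$$
It is Lipschitz, lies in $R$, and has the same endpoints as $\lambda|_I$.

*Step 1: the cost of bending.* Write $z=z_t(\lambda)$ and $\xi=\hat\lambda-\lambda$. By (8),
$$|\theta'|\le\frac Cs,\qquad\frac{|r'|}r\le\frac1s,\qquad\Big|\frac{dz}{dt}\Big|\le\frac{2|z|}s .$$
So (6) gives $|\frac d{dt}\kappa_t(z_t(\lambda))|\le CW_t(z)/s$ for almost every $t$. Since $|\lambda(t)|\le s|z|$ and $|b|\le|z|$, we get
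$$|\xi'|\le CV_t(z),\qquad|\hat\lambda'-\kappa_t(z)\,b|\le CV_t(z). \tag{9}$$
By (7), (8) and $sr^4=\eta^2/s$,
$$\int_{\mathcal L}\int_IV_t(z_t(\lambda))^2\,dt\,d\lambda\le C\Lambda\int_Isr^4\,dt\le C\eta^2\Lambda^2=C\delta. \tag{10}$$
In view of (4), this yields $\int_{\mathcal L}\big(\ell_0(\hat\lambda)-\ell_0(\lambda|_I)\big)\,d\lambda\le C\delta$.

On the other hand, $\ell_g(\hat\lambda)\ge\ell_g(\lambda|_I)-\Delta(\lambda)$, because the two curves have the same endpoints. Together with (3) and Lemma 3.1 we obtain
$$\int_{\mathcal L}\int_I\Big(u(t,\hat\lambda)F(t,\hat\lambda,\hat\lambda')-G(t,z_t(\lambda))\Big)\,dt\,d\lambda\ge-C\delta. \tag{11}$$

*Step 2: the density of the bent curves.* We have $G(t,\Psi_t(z))=u(t,\hat\lambda)F(t,\hat\lambda,\kappa_t(z)b)$. By (9), this differs from the first term in (11) by at most $C|u(t,\hat\lambda)|\,V_t(z)$. By (5) and Lemma 3.1,
$$\int_I\int_{\{|z_t(\lambda)|\le1\}}u(t,\hat\lambda)^2\,d\lambda\,dt\le\frac32\int_I\int_{B_1}u(t,sz_1)^2\,s\,dz\,dt\le3\int_Ru^2\le C\delta. \tag{12}$$
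By (10), (12) and the Cauchy–Schwarz inequality, we may thus replace the first term in (11) by $G(t,\Psi_t(z))$ at the price of an error $C\delta$. Using (5) again, we find
$$\pm\frac12\int_I\beta s\Big(\int_{B_r}G\,dz-r^2\int_{B_1}G\,dz\Big)dt\ge-C\delta .$$
Finally, by (12),
$$\int_Isr^2\int_{B_1}|G|\,dz\,dt\le C\sqrt\delta\,\Big(\int_Isr^4\,dt\Big)^{1/2}\le C\delta .$$
Since both signs are allowed, the proposition follows. ∎

## 4. Proofs of Theorem A and Theorem B

### 4.1 Proof of Theorem A

Put $e=\tilde d_g-\tilde d_0$. We first consider two distinct points $x,y\in\mathbb H^2$ with $\tilde d_0(x,y)\le\frac18$. We choose the Klein model so that $x=(-T,0)$ and $y=(T,0)$, where $0<T\le\frac1{16}$.

#### The upper bound

We use case (a). Let $\varphi=sr=\sqrt{\eta s}$. Then $|\varphi'|\le r/2$ and $\varphi(\pm T)=2\eta$. For $\zeta=(\zeta_1,\zeta_2)\in B_1$ consider the curve $p_\zeta=\zeta_1\varphi$ over $I$, and denote by $\mathbb E$ the mean over $\zeta\in B_1$.

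By (4) and (8),
$$\ell_0(p_\zeta)\le\tilde d_0(x,y)+C\eta\Lambda .$$
By Proposition 3.2 and $sr^2=\eta$,
$$\int_I\beta\,\mathbb E\,G(t,r\zeta)\,dt=\frac1{\pi\eta}\int_I\beta s\int_{B_r}G\,dz\,dt\le C\omega .$$

We compare this integrand with that of $\ell_g(p_\zeta)-\ell_0(p_\zeta)$. We have $|p_\zeta'-r\zeta_2|\le2r$. Where $\beta\ne1$ we have $s\le5\eta$, so $1-\beta\le\sqrt5\,r$ everywhere. Therefore
$$\big|u(t,p_\zeta)F(t,p_\zeta,p_\zeta')-\beta\,G(t,r\zeta)\big|\le Cr\,|u(t,p_\zeta)| .$$
Moreover $\mathbb E\,u(t,p_\zeta)^2\le\varphi^{-1}\int_{-3/4}^{3/4}u(t,p)^2\,dp$. By the Cauchy–Schwarz inequality and Lemma 3.1,
$$\int_Ir\,\mathbb E|u(t,p_\zeta)|\,dt\le C\sqrt\delta\Big(\int_I\frac{r^2}\varphi\,dt\Big)^{1/2}=C\sqrt\delta\Big(\sqrt\eta\int_Is^{-3/2}\,dt\Big)^{1/2}\le C\sqrt\delta .$$

Altogether, $\mathbb E\,\ell_g(p_\zeta)\le\tilde d_0(x,y)+C\omega$. The endpoints of $p_\zeta$ are at hyperbolic distance at most $C\eta$ from $x$ and $y$. By Lemma 2.2 they are at $g$-distance at most $C\sqrt\delta$ from these points. Hence $e(x,y)\le C\omega$.

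Subdividing hyperbolic segments, we conclude that
$$e\le C\omega\,(1+\tilde d_0)\quad\text{on }\mathbb H^2\times\mathbb H^2. \tag{13}$$

#### The lower bound

We now use case (b), in which $r^2=4\eta$ is constant. For $\sigma\in[\frac18,\frac14]$ let
$$J(\lambda,\sigma)=\{t\in[-\sigma,\sigma]\mid|z_t(\lambda)|\le r\}.$$
This is an interval, and it is empty unless $|a|,|b|\le r$. Since $\beta=8\int_{1/8}^{1/4}\mathbf 1_{[-\sigma,\sigma]}\,d\sigma$, Proposition 3.2 and (3) give
$$8\int_{1/8}^{1/4}\int_{\mathcal L}(\ell_g-\ell_0)\big(\lambda|_{J(\lambda,\sigma)}\big)\,d\lambda\,d\sigma\ge-C\delta. \tag{14}$$
If $x',y'$ are the endpoints of $\lambda|_{J(\lambda,\sigma)}$, then the integrand is at most $\Delta(\lambda)+e(x',y')$. By (13) we always have $e(x',y')\le C\omega$.

For the lines with $|a|,|b|\le r/10$ there is a second estimate. For these lines $J(\lambda,\sigma)=[-\sigma,\sigma]$. Since $\sigma-T\ge\frac1{16}$, the broken geodesic $x'\,x\,y\,y'$ is a graph $\lambda+\xi$ with $|\xi'|\le Cr$ and $\xi(\pm\sigma)=0$. By (4) its hyperbolic length is at most $\tilde d_0(x',y')+C\eta$. Applying (13) to its first and last segments, we get
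$$e(x',y')\le e(x,y)+C\omega .$$

These lines have measure $r^2/25$, while all contributing lines have measure at most $4r^2$. So (14) and Lemma 3.1 yield
$$-C\delta\le C\delta+Cr^2\omega+\frac{r^2}{25}\,e(x,y).$$
Since $r^2=4\eta$ and $\delta=\eta\omega$, it follows that
$$e(x,y)\ge-C\omega\quad\text{whenever }\tilde d_0(x,y)\le\tfrac18. \tag{15}$$

#### Conclusion

Let $x,y\in\mathbb H^2$ be arbitrary, and take a $g$-shortest path from $x$ to $y$. Cut it into pieces whose endpoints are at hyperbolic distance exactly $\frac18$, followed by one piece whose endpoints are at distance at most $\frac18$. Applying (15) to each piece gives, for small $\delta_0$,
$$\tilde d_g(x,y)\ge(1-8C\omega)\,\tilde d_0(x,y)-C\omega .$$
Together with (13) this proves (ii).

Distances in $S$ are minima of distances between lifts, and the diameter of $g_0$ is bounded in terms of $\chi(S)$ and $i_0$. Hence (ii) implies (i). ∎

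### 4.2 Proof of Theorem B

Put $E=h^2A/2\pi$ and $a=\varepsilon/100$. By Proposition 2.1, a family of pairwise disjoint $2$-fingers has at most $2(E+\chi(S))$ members.

Fix $o\in S$ and let $d_o=d_g(o,\cdot)$. By smoothing $d_o$ (see [9]) we obtain a smooth function $f$ with $|f-d_o|<a$ and $|\nabla f|\le2$. By Sard's theorem and the coarea formula, there are regular values $t_j\in(ja,(j+1)a)$, $j\ge1$, such that the lengths $L_j$ of the level sets $f^{-1}(t_j)$ satisfy
$$\sum_jL_j\le\frac{2A}a. \tag{16}$$

Let $X\subset S$ be a set whose points have mutual distance at least $\varepsilon$. At most one of them satisfies $d_o<11a$. The others belong to the layers
$$X_j=\{x\in X\mid(j+10)a\le d_o(x)<(j+11)a\},\qquad j\ge1,$$
of which at most $\operatorname{diam}(g)/a$ are nonempty.

Fix a nonempty layer $X_j$, and let $U$ be the component of $\{f\le t_j\}$ containing $o$. It is a compact connected surface with smooth boundary, disjoint from $X_j$. On $\partial U$ we have $(j-1)a<d_o<(j+2)a$.

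For $x\in X_j$, let $y(x)\in\partial U$ be the last point in $U$ of a shortest geodesic from $o$ to $x$. Then
$$d_g(x,\partial U)>8a,\qquad d_g(x,y(x))<12a .$$
In particular, the points $y(x)$ have mutual distance greater than $76a$. We count them on three kinds of components of $\partial U$.

1. A component of length $\ell\ge16a$ contains at most $\max(1,\ell/(76a))\le\ell/(16a)$ of the points $y(x)$. These components contribute at most $L_j/(16a)$.

2. A component of length $\ell<16a$ contains at most one point $y(x)$. Suppose that it contains one, and that it bounds a component $D$ of $\overline{S\setminus U}$ which is a disc. Then $x\in D$ and $d_g(x,\partial D)>8a>\ell/2$, so $D$ is a $2$-finger. These discs are pairwise disjoint, so there are at most $2(E+\chi(S))$ of them.

3. Let $q$ be the number of components of $\partial U$ which do not bound a disc component of $\overline{S\setminus U}$. The union of $U$ with all the disc components is connected and has $q$ boundary circles, so its Euler characteristic is at most $2-q$. The other components of $\overline{S\setminus U}$ have nonpositive Euler characteristic. Hence $q\le2-\chi(S)$.

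Since $\chi(S)\le2$, we obtain
$$\#X_j\le\frac{L_j}{16a}+2E+4 .$$
Summing over the nonempty layers and using (16) gives
$$\#X\le1+\frac A{8a^2}+(2E+4)\frac{\operatorname{diam}(g)}a,$$
which is the stated bound.

A maximal set $X$ is an $\varepsilon$-net. Precompactness therefore follows from Gromov's criterion: a family of compact metric spaces of bounded diameter is precompact if, for every $\varepsilon>0$, its members have $\varepsilon$-nets of uniformly bounded cardinality. ∎

### 4.3 The case of a fixed conformal class: proof of Theorem C

Call $p\in S$ *singular* for a sequence of metrics $g_n$ if there is $c>0$ such that
$$\liminf_{n\to\infty}\operatorname{diam}_{g_n}(U)>c$$
for every neighbourhood $U$ of $p$. A singular point remains singular for every subsequence.

Suppose that $p_1,\dots,p_N$ are singular for some subsequence, with a common constant $c$. Choose disjoint isothermal coordinate discs $\{|z|\le1\}$ centred at these points. In one of them, let $\ell_n(t)$ be the $g_n$-length of the circle $\{|z|=t\}$. By the Cauchy–Schwarz inequality,
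$$\int_a^1\frac{\ell_n(t)^2}t\,dt\le2\pi\operatorname{area}(g_n)=2\pi\qquad\text{for }0<a<1 .$$
So there is a disc $D=\{|z|\le t\}$ with $t\in[a,1]$ whose boundary has $g_n$-length $\ell\le(2\pi/|\log a|)^{1/2}$.

For large $n$ the diameter of $D$ exceeds $c$, so $D$ contains a point at distance at least $c/2-\ell/4$ from $\partial D$. Given $k\ge2$, choose first $a$ small and then $n$ large. We obtain $N$ disjoint $k$-fingers of $g_n$. Applying Proposition 2.1 and letting $k\to\infty$ gives
$$N\le\chi(S)+\frac{h^2}{2\pi}.$$

We can therefore pass to a subsequence whose set $P$ of singular points has the largest possible cardinality. Let $p\notin P$. Then
$$\inf_{U\ni p}\ \limsup_{n\to\infty}\operatorname{diam}_{g_n}(U)=0,$$
since otherwise $p$ would be singular for a diagonal subsequence.

By the triangle inequality, the functions $d_{g_n}$ are thus equicontinuous on $(S\setminus P)\times(S\setminus P)$. They are pointwise bounded there, because they vanish on the diagonal and $S\setminus P$ is connected. The Arzelà–Ascoli theorem gives the required subsequence. If $h^2<2\pi(1-\chi(S))$, then $P$ is empty. ∎

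## 5. Evaluation

We test the hypotheses and the bounds of the three theorems on examples.

### 5.1 The volume entropy

Let $t$ be the hyperbolic distance from a point $p$. Near $p$, the function $1/(t|\log t|)$ is square integrable, but its integral along a radius diverges. Truncating and smoothing it gives radial functions $\psi\ge0$ with arbitrarily small $L^2$-norm and arbitrarily large radial integral.

The metric $g=(1+\psi)^2g_0$ dominates $g_0$, so $h_{vol}(g)\le1$. Its area is almost that of $g_0$, and its diameter is as large as we wish. Hence Theorem A fails for $h_{vol}$, even qualitatively. By Proposition 2.1, the topological entropy of these metrics stays away from $1$.

### 5.2 Smooth perturbations

Let $f$ be a smooth function of mean zero which equals $-1$ on a small hyperbolic disc, and set
$$g_\tau=\frac{(1+\tau f)^2}{1+\tau^2\langle f^2\rangle}\,g_0 .$$
These metrics have the same area as $g_0$. By [11], the topological entropy depends smoothly on the parameter in a smooth family of Anosov flows. By (1), the function $\tau\mapsto h_{top}(g_\tau)$ has a minimum at $0$. Thus $h_{top}(g_\tau)\le1+C\tau^2$ for small $\tau>0$.

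On the disc, however, $d_{g_\tau}\le(1-\tau)d_0$. So the exponent $\frac12$ in Theorem A cannot be raised.

### 5.3 Long collars

Consider hyperbolic metrics $g_0$ with one closed geodesic of length $\ell\to0$, while the lengths of the other primitive closed geodesics stay bounded below. On the collar of the short geodesic,
$$g_0=w^2(dx^2+dy^2),\qquad x\in\mathbb R/\mathbb Z,\qquad w=\frac\ell{\cos\ell y}.$$
Replace $\log w$ by a convex smoothing from above of $\max(\log w,\frac23\log\ell)$.

The new metric dominates $g_0$ and has nonpositive curvature, so its topological entropy is at most $1$. The area increases by $O(\ell^{1/3})$. The diameter becomes of order $\ell^{-1/3}$, whereas that of $g_0$ is $O(|\log\ell|)$. So the constants in Theorem A must depend on the injectivity radius.

### 5.4 Spheres

Spheres of revolution have zero topological entropy, since their geodesic flows are circle extensions of flows on surfaces. The metrics $dt^2+f(t)^2d\vartheta^2$, $t\in[0,2]$, have diameter at most $2$. If $f$ is large on $[\frac12,\frac32]$, they contain many points at mutual distance at least $\frac12$. So the area bound in Theorem B cannot be dropped.

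Neither can $h_{top}$ be replaced there by $h_{vol}$. A round sphere with many very thin fingers of length $1$ has bounded area and diameter, and its volume entropy is zero.

Finally, consider long capped cylinders of area $1$, parametrized conformally by $S^2$ so that the middle circle is the equator. They have zero entropy and blow up at both poles. So the bound $\#P\le2$ which Theorem C gives in this case is attained.

## Appendix A. Katok's theorem

We prove Proposition 1.1, following the argument of [10]. Put $h=h(\Gamma,\rho)$ and $f_t(v)=\tilde d_\rho(c_v(0),c_v(t))$.

The third inequality is the Cauchy–Schwarz inequality. The second follows from $f_L(v)\le\int_0^L\rho(c_v(t))\,dt$ and the invariance of $m$ under the geodesic flow.

For the first, we may assume that $h<\infty$. The triangle inequality and the invariance of $m$ give $\int f_{nL}\,dm\le n\int f_L\,dm$. It therefore suffices to show that
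$$m\{f_t\le bt\}\to0\quad\text{as }t\to\infty,\qquad\text{for every }0<b<1/h .$$

Let $K\ni o$ be a compact set whose translates cover $\mathbb H^2$, and choose $b'$ with $bh<b'<1$. In what follows, constants may depend on $\Gamma$, $\rho$, $b$ and $b'$.

If $c_v(0)\in K$, $c_v(t)\in\gamma K$ and $f_t(v)\le bt$, then $\tilde d_\rho(o,\gamma o)\le bt+O(1)$. There are $O(e^{b't})$ such elements $\gamma$. For fixed $\gamma$ and $x\in K$, the unit vectors $v$ at $x$ with $c_v(t)\in\gamma K$ have angular measure $O(e^{-t})$, because $\gamma K$ has bounded hyperbolic diameter. Hence
$$m\{f_t\le bt\}=O(e^{(b'-1)t}),$$
which tends to zero. ∎
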